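\documentclass[12pt]{article}
\usepackage{anysize,url}
\usepackage{amsfonts,amsmath,amssymb}

\title{An Exponential Bound for the Number of\\
Lattice Triangulations in Every Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\def\endofpr{\hfill$\square$\par\medskip}
\def\Z{\mathbb{Z}}
\def\R{\mathbb{R}}
\def\cS{\mathcal{S}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\maketitle

\begin{abstract}
The number $f(P)$ of lattice triangulations of a $d$-dimensional lattice
polytope $P$ of normalized volume $V$ satisfies
\[
f(P)\ \ \le\ \ (5d)^{40\,V}.
\]
This is best possible in both $d$ and $V$, up to the absolute constant in the
exponent. We deduce that the cube $[0,n]^d$ has $2^{(c_d+o(1))n^d}$ lattice
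triangulations, for a finite constant~$c_d$. Exponential bounds were known in
the plane, by work of Orevkov \cite{Ore} and Anclin \cite{Anc}.
\end{abstract}

Let $P\subset\R^d$, $d\ge2$, be a convex $d$-polytope with vertices in $\Z^d$,
and let $V=\Vol(P):=d!\vol(P)$ be its normalized volume. A \textbf{tile} is a
$d$-dimensional lattice simplex contained in $P$. A \textbf{dissection} is a
set of tiles that cover $P$ and have disjoint interiors. It has at most $V$
members, since the normalized volume of a tile is a positive integer. It is a
\textbf{triangulation} if any two of its tiles intersect in a common face. A
triangulation is \textbf{maximal} if every point of $P\cap\Z^d$ is a vertex,
and \textbf{unimodular} if every tile has normalized volume~$1$. We write
$f(P)\ge f^{\rm max}(P)\ge f^{\rm uni}(P)$ for the numbers of all, of maximal
and of unimodular triangulations.

The problem of finding the asymptotics of $\log f([0,n]^d)$ goes back to
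Orevkov \cite{Ore}, who showed that the order is $n^2$ for $d=2$. Anclin
\cite{Anc} proved $f^{\rm uni}([0,m]\times[0,n])<2^{3mn}$, and the best
possible constant in place of $3$ lies between $2.118$ and $2.777$; see
\cite{Ore2,Wel}. Anclin's argument counts sets of non-crossing edges. This
cannot work in general, as for $d\ge4$ there are grids with $N$ points that
carry $N^{\Theta(N)}$ such sets~\cite{DMS}.

For fixed $d\ge3$ we know of no earlier bound of smaller order than the obvious
$2^{O(V\log V)}$, even for the unimodular triangulations of $[0,n]^3$. Two
related numbers are known to be exponential. One is the number of
\emph{regular} triangulations, because these are determined by their
GKZ-vectors \cite{GKZ}; see \cite{DMR} for a count of this kind. The other is
the number of \emph{combinatorial types} of triangulations, by Adiprasito and
Benedetti \cite{AB}; their result does not bound the number of ways to realize
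a type in the lattice. Here we bound the number of all triangulations.

\begin{thm}\label{thm:main}
Every lattice $d$-polytope $P$ of normalized volume $V$ satisfies
\[
f(P)\ \ \le\ \ (5d)^{40\,V}.
\]
In particular, $f([0,n]^d)=2^{O(n^d)}$ for each fixed $d$.
\end{thm}

In every dimension there are prisms with $d^{(1-o(1))V}$ unimodular
triangulations as $V\to\infty$. So $V\log d$ is the correct order for
$\log f(P)$ in the worst case. We have not optimized the constant $40$, and for
$d=2$ the known bounds are better. Theorem~\ref{thm:cap} at the end of the paper
gives the asymptotics $\log_2 f(nP)\sim c_d\vol(P)\,n^d$, where $c_d$ does not
depend on $P$ and satisfies $\log c_d=d\log d-O(d)$.

\section*{The Sieve Approach}

We describe a triangulation in two stages. First we name a small set of its
tiles, a sieve, which rules out every lattice simplex that overlaps many tiles.
Only linearly many simplices pass the sieve, and this already gives an
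exponential bound for fixed~$d$. In the second stage we add the tiles one at a
time, which gives the right dependence on~$d$.

A sieve is an $\varepsilon$-net in the sense of Haussler and Welzl \cite{HW}.
Our use of it for counting is modelled on the fingerprints of Kleitman and
Winston \cite{KW} and on the count of crossing-free graphs in \cite{ACNS}.
Closing up a triangulation around a ridge, as in Case~1 below, is an idea from
the theory of locally constructible spheres \cite{DJ,BZ}. Counting faces by
their barycenters extends Anclin's use of midpoints.

\medskip
\textsc{Notation}: We put
\[
b:=4d,\qquad K:=b^6,\qquad D:=d(d+1).
\]
Points, and simplices through their vertex lists, are ordered
lexicographically.

\begin{defn}
A \textbf{candidate} is a lattice simplex $C$ of some dimension $j$,
$1\le j\le d$, that lies in a $j$-dimensional face of $P$. A tile $A$
\textbf{blocks} $C$ if $\dim(A\cap C)=j$. The \textbf{load} of $C$ with respect
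to a dissection $T$ is
\[
w_T(C)\ \ :=\ \sum_{A\in T,\ A\text{ blocks }C}\Vol(A).
\]
For a set $S$ of tiles, $U(S)$ is the set of candidates that no member of $S$
blocks.
\end{defn}

The candidates of dimension $d$ are the tiles, and $T\setminus S\subseteq U(S)$
for all $S\subseteq T$. Every load is at most $V$. Note that $U(S)$ can be
computed from $P$ and $S$, without knowing~$T$.

Let $A$ be a tile with barycentric coordinates $\lambda_0,\dots,\lambda_d$, let
$B$ be a face of $A$ of positive dimension, and let $k\ge\Vol(A)$ be an integer.
The convex set
\[
N_k(A,B)\ \ :=\ \ \Big\{x\in\aff(B)\ \Big|\
|\lambda_i(x)|\le\frac{2dk}{\Vol(A)}\ \text{ for all }i\Big\}
\]
will be called a \textbf{box}.

\begin{lemma}\label{lem:box}
{\rm(a)} If $\dim B=j$, then for each integer $q\ge1$ the box $N_k(A,B)$
contains at most $(5qdk)^j$ points of $\frac1q\Z^d$.

{\rm(b)} Let $T$ be a dissection and $C$ a $j$-dimensional candidate with
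$w_T(C)\le k$. Then $C\subseteq N_k(A,B)$ for some $A\in T$ with $\Vol(A)\le k$
and some $j$-face $B$ of $A$.

{\rm(c)} At most $V(5dk)^D$ candidates satisfy $w_T(C)\le k$.
\end{lemma}

\textsc{Proof}: (a) The edge vectors of $A$ generate a sublattice
$\Lambda\subseteq\Z^d$ of index $v:=\Vol(A)$. So $\frac1q\Z^d$ consists of $v$
cosets of $\frac1q\Lambda$. On one coset the values of $\lambda_i$ differ by
multiples of $\frac1q$, so at most $4qdk/v+1\le5qdk/v$ of them occur in the box.
The points of $\aff(B)$ are determined by $j$ of the coordinates. The number of
points is therefore at most $v\,(5qdk/v)^j\le(5qdk)^j$.

(b) Let $\mu$ be Lebesgue measure on $\aff(C)$, scaled so that $\mu(C)=1$. The
tiles of $T$ that block $C$ cover it up to a null set. Summing over these tiles
we get
\[
\sum_A\mu(A\cap C)\ \ \ge\ \ 1\ \ \ge\ \ \sum_A\Vol(A)/k.
\]
So one of them has $\mu(A\cap C)\ge v/k$, where $v:=\Vol(A)\le k$. Let $G$ be
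the $j$-face of $P$ that contains $C$. Then $B:=A\cap G$ is a face of $A$ which
contains $A\cap C$. Hence $\dim B=j$ and $C\subseteq\aff(B)$.

Fix $i$, and let $\ell$ be the length of the interval $\lambda_i(C)$. We claim
that $\ell\le jk/v$, and may assume $\ell>0$. Let $s(t)$ be the
$(j-1)$-dimensional volume of the section $C\cap\{\lambda_i=t\}$, scaled so that
$\int s(t)\,dt=1$. The simplex $C$ contains the two cones over this section
whose apices minimize and maximize $\lambda_i$ on $C$. Together they have
measure $s(t)\ell/j$, so $s(t)\le j/\ell$. Since $0\le\lambda_i\le1$ on $A$,
\[
\frac vk\ \ \le\ \ \mu(A\cap C)\ \ \le\ \ \int_0^1s(t)\,dt\ \ \le\ \ \frac j\ell,
\]
which is the claim. As $\lambda_i(C)$ meets $[0,1]$, we obtain
$|\lambda_i|\le1+dk/v\le2dk/v$ on $C$.

(c) By (b), such a candidate is the convex hull of $d+1$ lattice points, not
necessarily distinct, from one of at most $V$ boxes $N_k(A,A)$. Now apply (a)
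with $q=1$ and $j=d$.
\endofpr

\begin{defn}
A \textbf{$k$-sieve} for a dissection $T$ is a subset $S\subseteq T$ such that
$w_T(C)\le k$ for all $C\in U(S)$.
\end{defn}

\begin{lemma}\label{lem:sieve}
There is a family $\cS$ of at most $e^V$ sets of tiles, depending only on $P$,
which contains a $K$-sieve for every dissection of $P$.
\end{lemma}

\textsc{Proof}: For $k=2^iK$, $i\ge0$, we construct a family $\cS_k$ that
contains a $k$-sieve for every dissection, by downward induction on $i$. For
$k\ge V$ take $\cS_k:=\{\emptyset\}$. For $k<V$ put
\[
M:=V(10dk)^D,\qquad L:=\ln\frac{kM}{V},\qquad t:=(L+2)\frac Vk.
\]
Let $\cS_k$ consist of all sets $S\cup S'$, where $S\in\cS_{2k}$ satisfies
$|U(S)|\le M$, and $S'$ is a set of at most $t$ tiles from $U(S)$.

Let $T$ be a dissection and $S\in\cS_{2k}$ a $2k$-sieve for it. Then
$|U(S)|\le M$ by Lemma~\ref{lem:box}(c). We enlarge $S$ greedily. Suppose that
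$h\ge1$ candidates of load greater than $k$ are still unblocked, and that
$A\in T$ blocks $h_A$ of them. The sum $\sum_{A\in T}\Vol(A)\,h_A$ is the total
load of these candidates, so it exceeds $kh$. Hence $h_A>kh/V$ for some $A$. We
add this tile, which lies in $T\setminus S\subseteq U(S)$.

After at most $\lceil LV/k\rceil$ steps we have $h\le Me^{-L}=V/k$, and after at
most $V/k$ further steps we have $h=0$. Since $V/k>1$, we have added at most $t$
tiles. So $\cS_k$ contains a $k$-sieve for~$T$.

To bound $|\cS_k|$, let $z:=e^{-L}<1$. The number of subsets of size at most $t$
in a set of size at most $M$ does not exceed
\[
z^{-t}(1+z)^M\ \ \le\ \ \exp(Lt+zM)\ \ =\ \ \exp\big((L+1)^2\,V/k\big).
\]
We have $D+1\le b^2/8$ and $10dk\le2^ib^8\le b^{8(i+1)}$, so
\[
L+1\ \ =\ \ \ln(ek)+D\ln(10dk)\ \ \le\ \ (D+1)\ln(10dk)\ \ \le\ \ (i+1)\,b^2\ln b.
\]
As $b\ge8$, the family $\cS:=\cS_K$ satisfies
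\[
\ln|\cS|\ \ \le\ \ V\Big(\frac{\ln b}{b}\Big)^2\sum_{i\ge0}\frac{(i+1)^2}{2^i}
\ \ =\ \ 12\Big(\frac{\ln b}{b}\Big)^2V\ \ <\ \ V.
\]
\endofpr

This already proves an exponential bound. If $S\in\cS$ is a $K$-sieve for $T$,
then $T\setminus S$ is a subset of size at most $V$ of the set $U(S)$, which has
at most $V(5dK)^D$ elements. So the number of dissections of $P$ is at most
\begin{equation}\label{eq:diss}
e^V\big(e\,(5dK)^D\big)^V\ \ \le\ \ (5d)^{7d(d+1)V}.
\end{equation}

For triangulations we now remove the factor $d(d+1)$ from the exponent. A facet
of a tile is \textbf{inner} if it does not lie in the boundary of $P$, and
\textbf{outer} otherwise. Two tiles of a triangulation are \textbf{neighbors} if
they share a facet. A tile has one neighbor for each inner facet, and the graph
of this relation is connected. The \textbf{core} of a tile is the face spanned
by the vertices opposite to its inner facets.

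\begin{lemma}\label{lem:core}
Let $A$ be a tile of a triangulation $T$, with $j+1\ge1$ inner facets and core
$B$. Let $F$ be an inner facet of $A$, and put $E:=B\cap F$.

{\rm(a)} $G:=P\cap\aff(B)$ is a $j$-dimensional face of $P$.

{\rm(b)} $G$ is determined by $P$, $F$, $E$ and the side of $F$ on which $A$
lies.

{\rm(c)} No other tile of $T$ meets the relative interior of $B$.
\end{lemma}

\textsc{Proof}: The hyperplanes of the $d-j$ outer facets of $A$ support $P$,
and their intersection is $\aff(B)$. This gives (a).

The outer facets of $A$ are opposite to those vertices $u$ of $F$ that are not
in $E$. Fix such a $u$, and let $R$ be the facet of $F$ opposite to $u$. The two
facets of $A$ through $R$ are $F$ and the outer facet opposite to $u$. They
bound a wedge that contains the whole part of $P$ on the given side of $F$. If
$\tilde A$ is any other tile with the same $F$, $E$ and side, then each of
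$A,\tilde A$ lies in the wedge of the other. So the two wedges agree. Thus the
outer facets of $A$ and of $\tilde A$ span the same hyperplanes, which
gives~(b).

A point $y$ in the relative interior of $B$ lies on no inner facet of $A$. Near
$y$, therefore, $A$ is defined by inequalities that hold on all of $P$. So $A$
contains a neighborhood of $y$ in $P$, and (c) follows.
\endofpr

\textsc{Proof of Theorem~\ref{thm:main}:}\\
We encode a triangulation $T$ by a $K$-sieve $S\in\cS$ for $T$, the first tile
of $T$, and a word whose letters are the digits $0,\dots,b-1$ and a
separator~$\#$.

The word is written while the tiles are \textbf{laid} one at a time. At the
start only the first tile is laid. A tile is \textbf{open} when it is laid, and
may be \textbf{closed} later. As long as some tile is not laid, we perform one
of the following two steps. In each case we check that a reader who knows $P$,
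$S$ and the state before the step can repeat it from the letters written.
\smallskip

\textbf{Case 1:} Some tile is open.\\
Let $A$ be the open tile that was laid earliest. We look for an unlaid neighbor
$A'$ of $A$ that has a second laid neighbor. If there is none, we write $\#$ and
close $A$.

Otherwise we lay the first such $A'$. Let $F$ and $F'$ be the facets that it
shares with $A$ and with a second laid neighbor. We write two digits, which name
the facet $F$ of $A$ and the facet $R:=F\cap F'$ of $F$. The facets of laid
tiles that contain $R$ are cyclically ordered around $R$, and none of them
enters the interior of $A'$. So $F'$ is the one that follows $F$ when we turn
away from $A$. The reader thus finds $A'=\conv(F\cup F')$.
\smallskip

\textbf{Case 2:} All laid tiles are closed.\\
By connectivity there is an inner facet that belongs to exactly one laid tile.
Let $F$ be the first one. We lay the tile $A'$ on its other side. Let $j+1$ be
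the number of inner facets of $A'$; we call $j$ the \textbf{size} of the step.
If $A'\in S$, we write nothing, since the reader sees that $S$ has a member with
facet $F$ on that side.

Suppose that $A'\notin S$. Let $B$, $E$ and $G$ be as in Lemma~\ref{lem:core}
for $A'$ and $F$, and let $x$ be the vertex of $A'$ opposite to $F$. Then
$B=\conv(E\cup\{x\})$. We write $j$ digits, which name the vertices of $E$ among
those of $F$, and then $\#$. By Lemma~\ref{lem:core}(b) the reader now knows
$G$. If $j=0$, then $G=\{x\}$ and the step is complete.

If $j\ge1$, then $B$ is a candidate, and $B\in U(S)$ by
Lemma~\ref{lem:core}(c). So $x$ belongs to
\[
X(G,E)\ \ :=\ \ \big\{y\in (G\cap\Z^d)\setminus\aff(E)\ \big|\
\conv(E\cup\{y\})\in U(S)\big\},
\]
a set which the reader can compute. Let $x$ be its $r$-th element. We write $r$
in base $b$, and then $\#$. The reader finds $x$, and $A'=\conv(F\cup\{x\})$.
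\smallskip

So the code determines $T$. To bound the length of the word we need two
estimates. The first is
\begin{equation}\label{eq:sizes}
\sum j\ \ \le\ \ 2V,
\end{equation}
where the sum runs over all steps of Case~2. Before such a step every unlaid
tile has at most one laid neighbor. Indeed, if it had two, then the rule of
Case~1 would not have allowed us to close the second of them. In particular,
$j$ neighbors of $A'$ are unlaid, and in this step each of them gains a laid
neighbor. A given tile can gain a laid neighbor in this way at most twice,
because once it has two, it must be laid before Case~2 occurs again. This
proves~\eqref{eq:sizes}.

The second estimate says that the numbers $r$ are small on average:
\begin{equation}\label{eq:ranks}
\sum \frac{r}{b^{16j+1}}\ \ \le\ \ V,
\end{equation}
where the sum runs over all steps in which some $r$ is written. Fix $j\ge1$, and
let $p_j$ be the sum of $|X(G,E)|$ over all $j$-faces $G$ of $P$ and all
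$(j-1)$-faces $E\subseteq G$ of $T$. The pair $(E,y)$ determines $G$, so $p_j$
counts pairs $(E,y)$ for which $\conv(E\cup\{y\})$ is a $j$-dimensional
candidate in $U(S)$.

Such a candidate has load at most $K$. By Lemma~\ref{lem:box}(b) it lies in one
of at most $V\binom{d+1}{j+1}\le Vd^{\,j+1}$ boxes of dimension $j$. By
Lemma~\ref{lem:box}(a) each box contains at most $(5dK)^j$ lattice points $y$.
It contains at most $(5jdK)^j$ faces $E$, since the barycenters of these are
distinct points of $\frac1j\Z^d$. Hence
\[
p_j\ \ \le\ \ Vd\,(25d^4K^2)^j\ \ \le\ \ Vd\,b^{16j}\,10^{-j}.
\]
A pair $(G,E)$ occurs in at most two steps: $E$ lies in at most two $j$-faces of
$T$ that are contained in $G$, and by Lemma~\ref{lem:core}(c) each of these is
the core of at most one tile. So the numbers $r$ written in steps of size $j$
add up to at most $2p_j$. The left side of \eqref{eq:ranks} is thus at most
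$\frac{2Vd}{b}\sum_{j\ge1}10^{-j}\le V$.

A number $r$ with $16j+1+s$ digits, $s\ge1$, satisfies
$r/b^{16j+1}\ge b^{s-1}\ge s$. So every $r$ has at most $16j+1+r/b^{16j+1}$
digits. By \eqref{eq:sizes} and \eqref{eq:ranks}, all the numbers $r$ together
take at most $32V+V+V=34V$ letters. The faces $E$ take at most $2V$ letters, and
the closing of tiles at most $V$. Apart from these, at most two letters are
written for each tile that is laid. So the word has at most $39V$ letters. The
reader stops when $P$ is covered, so we may pad it to exactly this length.

Finally, $P$ contains at most $V+d$ lattice points. To see this, order the tiles
of a maximal triangulation so that each one after the first has an earlier
neighbor, and hence adds at most one vertex. So there are at most
$\binom{V+d}{d+1}\le(d+2)^V$ choices for the first tile. Since
$e(d+2)(4d+1)\le25d^2$ for $d\ge2$, we conclude that
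\[
f(P)\ \ \le\ \ e^V\,(d+2)^V\,(4d+1)^{39V}\ \ \le\ \ (5d)^{40V}.
\]
\endofpr

The bound \eqref{eq:diss} does not need convexity. Let $P$ be any finite union
of lattice $d$-simplices, and take only the tiles as candidates. Then
Lemmas~\ref{lem:box} and~\ref{lem:sieve} hold with the same proofs, with $B=A$
throughout. So every such region has at most $(5d)^{7d(d+1)V}$ dissections.

With an extra factor $(d+2)^V$ the same bound holds for tilings by arbitrary
convex lattice polytopes, face-to-face or not. Indeed, triangulate each piece
and choose a rooted spanning tree on its simplices. The tiling is determined by
the resulting dissection, if we record for each simplex either that it is a root
or which facet leads to its parent.

\section*{Capacities and Lower Bounds}

In the plane the limit of $\log_2f^{\rm uni}([0,n]^2)/n^2$ is called the limit
capacity; it exists because unimodular triangulations of adjacent rectangles
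always fit together \cite{KZ}. They need not fit together in higher dimensions,
but the limit still exists.

\begin{thm}\label{thm:cap}
For each $d\ge2$ there are constants $c_d$, $c_d^{\rm max}$ and $c_d^{\rm uni}$
such that, for every lattice $d$-polytope $P$ and $n\to\infty$,
\[
\frac{\log_2f(nP)}{\vol(nP)}\to c_d,\qquad
\frac{\log_2f^{\rm max}(nP)}{\vol(nP)}\to c_d^{\rm max},\qquad
\frac{\log_2f^{\rm uni}([0,n]^d)}{n^d}\to c_d^{\rm uni}.
\]
They satisfy
\[
2^{-d}\,d!\ \ \le\ \ c_d^{\rm uni}\ \ \le\ \ c_d^{\rm max}\ \ \le\ \ c_d\ \ \le\ \
40\,d!\,\log_2(5d).
\]
\end{thm}

We use the standard operation of \textbf{placing} \cite[Section~4.3]{DRS}. Given
a triangulation of a polytope $Q$, which may be empty or of lower dimension, and
a point $p\notin Q$, one joins $p$ to all faces that are visible from $p$. This
extends the triangulation to $\conv(Q\cup\{p\})$. Suppose that $Q$ and $p$ lie
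in a closed half-space with boundary $H$. Then the triangulation induced in $H$
is unchanged if $p\notin H$, and it changes by placing $p$ if $p\in H$.

\begin{lemma}\label{lem:glue}
Let $P_1,\dots,P_s$ be distinct $d$-cells of a polyhedral subdivision of $P$
into lattice polytopes, and let $Q_i$ be a lattice $d$-polytope in the interior
of $P_i$. Then $g(P)\ge\prod_i g(Q_i)$ holds for $g=f$ and for
$g=f^{\rm max}$.
\end{lemma}

\textsc{Proof}: It suffices to extend given triangulations of the $Q_i$ to $P$.
Fix an order on the vertices of the subdivision. In each $d$-cell place the
vertices of that cell in this order, starting from the triangulation of $Q_i$ if
the cell is $P_i$, and from the empty set otherwise. Each proper face of a cell
misses all $Q_i$, so it is triangulated by placing its own vertices in order.
Hence the triangulations of the cells fit together.

If the given triangulations are maximal, we then insert the unused lattice
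points by stellar subdivisions. These points lie outside the $Q_i$, so the tiles
in the $Q_i$ are not changed.
\endofpr

\textsc{Proof of Theorem~\ref{thm:cap}:}\\
Let $g$ be $f$ or $f^{\rm max}$, and put $\gamma_n(P):=\log_2g(nP)/\vol(nP)$. By
Theorem~\ref{thm:main},
\[
c\ \ :=\ \ \limsup_{n\to\infty}\gamma_n([0,1]^d)\ \ \le\ \ 40\,d!\,\log_2(5d).
\]
Fix $m$. Take the Delaunay subdivision of the point set formed by the vertices
of $nP$ and the points of $(m+2)\Z^d$ in $nP$. A cube of the grid $(m+2)\Z^d$ is
a cell of it whenever its circumscribed ball lies in the interior of $nP$. There
are $(1-o(1))\vol(nP)/(m+2)^d$ such cubes, and each has a lattice translate of
$[0,m]^d$ in its interior. Lemma~\ref{lem:glue} gives
$\liminf\gamma_n(P)\ge\log_2g([0,m]^d)/(m+2)^d$. As $m$ was arbitrary,
$\liminf\gamma_n(P)\ge c$ for every $P$.

For the converse choose a lattice translate $Q$ of some $[0,m]^d$ that has $P$
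in its interior. The lower faces of $\conv(P\times\{0\}\cup Q\times\{1\})$
project to a subdivision of $Q$ into lattice polytopes $P_1=P,P_2,\dots,P_s$.
Let $z_i$ be a sum of $d+1$ affinely independent vertices of $P_i$. Then
$nP_i+z_i$ lies in the interior of $(n+d+1)P_i$, so
$g((n+d+1)Q)\ge\prod_ig(nP_i)$ by Lemma~\ref{lem:glue}. Using the lower bound
for $P_2,\dots,P_s$ we get
\[
c\,\vol(Q)\ \ \ge\ \ \vol(P)\,\limsup_{n\to\infty}\gamma_n(P)\ +\
c\,\big(\vol(Q)-\vol(P)\big).
\]
Since $c$ is finite, $\limsup\gamma_n(P)\le c$. This proves the first two
limits.

Now let $u(n):=f^{\rm uni}([0,n]^d)$. A unimodular triangulation of a
rectangular block extends to a further layer of thickness one on any facet. To
do this, order the vertices in the facet, and give the prism over each simplex
of the facet the staircase triangulation for this order. So $u(n)$ is
non-decreasing.

The unimodular triangulations of $[0,m]^d$ induce $\beta_m=2^{O(m^{d-1})}$
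different triangulations on the boundary, by Theorem~\ref{thm:main} for the
facets (for $d=2$ we have $\beta_m=1$). So at least $u(m)/\beta_m$ of them agree
on the boundary. Fold $[0,km]^d$ onto $[0,m]^d$ by reflections, and pull back
any one of these triangulations to each of the $k^d$ subcubes. The pieces fit
together, so $u(km)\ge(u(m)/\beta_m)^{k^d}$. With monotonicity this gives
\[
\liminf_{n\to\infty}\frac{\log_2u(n)}{n^d}\ \ \ge\ \
\frac{\log_2u(m)}{m^d}-O\Big(\frac1m\Big)
\]
for all $m$. So the third limit exists as well.

It remains to bound $u(n)$ from below. Put $a:=\lfloor d/2\rfloor$ and
$a':=d-a$, and write $\Delta_a$ for a unimodular $a$-simplex with vertices
labelled $0,\dots,a$. The standard triangulation of $[0,n]^a$ has $a!\,n^a$
tiles, with vertices $x,\ x+e_{\pi(1)},\ x+e_{\pi(1)}+e_{\pi(2)},\dots$ for a
lattice point $x$ and a permutation $\pi$. Labelling each lattice point by its
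coordinate sum modulo $a+1$ defines a simplicial map onto $\Delta_a$ which is a
lattice isomorphism on each tile. Do the same for $a'$ and take the product. We
obtain a subdivision of $[0,n]^d$ into $a!\,a'!\,n^d$ cells, and a map onto
$\Pi:=\Delta_a\times\Delta_{a'}$ which is a lattice isomorphism on each cell.

In the face $\Pi_0:=\Delta_a\times\Delta_a$ of $\Pi$ consider the $2a+2$
vertices $(i,i)$ and $(i,i+1)$, with labels taken modulo $a+1$. They correspond
to the edges of a Hamiltonian cycle in $K_{a+1,a+1}$, so they form a minimal
affinely dependent set. Their convex hull $Z$ therefore has dimension $2a$, all
its proper faces are simplices, and it has two triangulations on these vertices.
Extend both to $\Pi$ by placing the remaining vertices in the same order. The
two resulting triangulations $T_+\ne T_-$ are unimodular, as is every
triangulation of a product of two unimodular simplices on its vertices
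\cite[Section~6.2]{DRS}. They agree on each face of $\Pi$ that does not contain
$Z$, that is, on each face other than $\Pi_0$ and $\Pi$.

If $d$ is even, then $\Pi_0=\Pi$, and we may pull back $T_+$ or $T_-$ to each
cell independently. If $d$ is odd, each cell has exactly one facet that is
mapped onto $\Pi_0$. We then only have to make the same choice in two cells that
share such a facet. In both cases there are at least $\frac12a!\,a'!\,n^d$
independent choices. Since $\binom da\le2^{d-1}$, we get
$\log_2u(n)\ge2^{-d}\,d!\,n^d$ for all $n\ge1$.
\endofpr

The lower bound shows that the argument for regular triangulations cannot be
extended to all of them. The GKZ-vector of a triangulation lists, for each of
the $N$ lattice points of $P$, the total normalized volume of the tiles that
have this point as a vertex. Its entries are non-negative integers with sum
$(d+1)V$, so there are at most $\binom{(d+1)V+N-1}{N-1}$ such vectors. For
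$[0,n]^d$ and large $n$ this is $2^{O(d\log d)\,n^d}$, while there are at least
$2^{2^{-d}d!\,n^d}$ triangulations.

The prisms that show Theorem~\ref{thm:main} to be sharp are
$P=\Delta_{d-1}\times[0,n]$, with $V=dn$. Start with the bottom facet and raise
its $d$ vertices, one vertex by one unit at a time, until the top facet is
reached. Each move sweeps out a unimodular tile, and different sequences of
moves give different triangulations. Hence
\[
f^{\rm uni}(P)\ \ \ge\ \ \frac{(dn)!}{(n!)^d}\ \ \ge\ \ \frac{d^{\,V}}{(V+1)^d}.
\]
So the supremum of $f(P)^{1/V}$ over all lattice $d$-polytopes lies between $d$
and $(5d)^{40}$. We do not know whether it is $O(d)$.

\end{document}
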